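\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{lem}[definition]{Lemma}
\newtheorem{prob}[definition]{Problem}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\mc}{\mathcal}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ndiv}{\operatorname{div}}
\newcommand{\psum}{\sideset{}{^{*}}\sum}

\begin{document}

\title{Good lattice points beyond the averaging bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every dimension $d\geq 3$ there are rank-$1$ lattice rules with arbitrarily many nodes $N$ whose Zaremba index is at least $N/(\log N)^{d-2+1/(2d-2)}$. The classical bound of Korobov, Bakhvalov, and Hlawka has exponent $d-1$, and the expected exponent is $d-2$. We also improve Bakhvalov's error estimate for lattice rules by a power of $\log N$. The proof combines the geometry of numbers, expansion in $\SL_2(\F_P)$, and a densification argument.
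\end{abstract}

\maketitle

\section{Introduction}

\subsection{Integer Lattices and the Hyperbolic Cross}

Let $d,N\geq 2$ be integers, and let $g\in\Z^d$ be a vector whose coordinates are coprime to $N$. Consider the lattice
$$L(N,g):=\{x\in\Z^d: g\cdot x\equiv 0 \pmod N\}.$$
Put $x_j^+:=\max\{1,|x_j|\}$ and $\Pi(x):=x_1^+\dotsm x_d^+$. The \emph{Zaremba index} of $g$ is
$$\varrho(N,g):=\min\{\Pi(x):x\in L(N,g)\setminus\{0\}\}.$$
It measures the largest hyperbolic cross of frequencies on which the rank-$1$ lattice rule
\begin{equation}\label{eq:rule}
\int_{[0,1)^d}f(x)\,dx\approx\frac1N\sum_{a=0}^{N-1}f\left(\frac{ag}{N}\right)
\end{equation}
is exact. A basic question about these rules is how large $\varrho(N,g)$ can be.

The cross $\{\Pi(x)\leq T\}$ contains about $T(\log T)^{d-1}$ integer points, and a typical one lies in $L(N,g)$ for a proportion $1/N$ of the vectors $g$. Averaging over $g$ therefore produces a vector with
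\begin{equation}\label{eq:classical}
\varrho(N,g)\gg_d \frac{N}{(\log N)^{d-1}}.
\end{equation}
For prime $N$ this argument goes back to Korobov \cite{Kor59}, Bakhvalov \cite{Bak59}, and Hlawka \cite{Hla62}. Zaremba \cite{Zar74} extended it to composite moduli. We refer to \cite[Section 4]{Nie78} and \cite[Chapter 5]{Nie92} for surveys.

One expects to gain a further logarithm. If the events $x\in L(N,g)$ were independent, the cross would be avoided with probability roughly $\exp(-T(\log T)^{d-1}/N)$. There are about $N^{d-1}$ lattices to choose from, so this suggests that the optimal order is $N/(\log N)^{d-2}$. For $d=2$ the prediction is Zaremba's conjecture on bounded partial quotients \cite{Zar72}. Bourgain and Kontorovich \cite{BK14} proved it for almost all $N$. Moshchevitin, Murphy, and Shkredov \cite{MMS} improved \eqref{eq:classical} for $d=2$ and all large primes, and proofs of the conjecture appear in recent preprints of Shkredov \cite{Shk26}, for primes, and Zhang \cite{Zha26}.

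In higher dimensions there is no known substitute for continued fractions, or even for the Fibonacci lattices (see, e.g., \cite[Section 4]{Tem22}). To our knowledge, the following question is unanswered in the literature in every dimension $d\geq3$.

\begin{prob}\label{prob}
Can the exponent $d-1$ in \eqref{eq:classical} be lowered for infinitely many $N$?
\end{prob}

We show that it can, by an amount that tends to the predicted one as $d$ grows. Define
$$\gamma_d:=\frac{d}{d^2+(d-1)^2}<\frac1{2d-2}.$$

\begin{theorem}\label{thm:index}
Let $d\geq3$ and $\gamma>\gamma_d$. For all large $X$ there exist an integer $N=(1+o(1))X$ and a vector $g\in\Z^d$, with coordinates coprime to $N$, such that
$$\varrho(N,g)\geq\frac{N}{(\log N)^{d-2+\gamma}}.$$
\end{theorem}

Theorem \ref{thm:index} settles Problem \ref{prob}. It does not reach the predicted exponent $d-2$, and it prescribes the modulus only up to a factor $1+o(1)$.

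\subsection{Numerical Integration}

Let $\sigma>1$. Korobov's class consists of the periodic functions whose Fourier coefficients satisfy $|\hat f(x)|\leq\Pi(x)^{-\sigma}$. The largest error of \eqref{eq:rule} on this class is
$$P_\sigma(N,g):=\sum_{x\in L(N,g)\setminus\{0\}}\Pi(x)^{-\sigma}.$$
Bakhvalov \cite{Bak59} proved that for prime $N$ one can achieve $P_\sigma(N,g)\ll N^{-\sigma}(\log N)^{\sigma(d-1)}$. We improve on this order for every $\sigma$.

\begin{theorem}\label{thm:error}
Let $d\geq3$, $\sigma>1$, and $\gamma>\gamma_d$. For all large $X$ there exist an integer $N=(1+o(1))X$ and a vector $g\in\Z^d$, with coordinates coprime to $N$, such that
$$P_\sigma(N,g)\ll_{d,\sigma,\gamma} N^{-\sigma}(\log N)^{\sigma(d-1)-(\sigma-1)(1-\gamma)}.$$
\end{theorem}

Since $\varrho^{-\sigma}\leq P_\sigma$, Theorem \ref{thm:index} follows from Theorem \ref{thm:error}, applied with a slightly smaller $\gamma$ and a large $\sigma$.

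\subsection{Methods}

We cover the hyperbolic cross by boxes that are images of one another under diagonal maps, as is standard in multiplicative counting problems (see, e.g., \cite[Section 2]{Fre23}). The boxes are indexed by the integer points of a simplex. We choose $N$ and $g$ at random and bound from below the probability that all the boxes are avoided, adding one box at a time from the centre of the simplex outwards. This is in the spirit of the Lov\'asz local lemma and of its use by Peres and Schlag \cite{PS10}. For real vectors, Badziahin \cite{Bad13} obtained a comparable logarithmic gain by a Cantor construction, which does not produce rational vectors.

We need each new box to be almost independent of the earlier boxes that are not close to it. The lattice is described by $d$ integer linear forms, and each earlier box is insensitive to one of them. This gives independence up to an error that is exponentially small in the distance between boxes. The difficulty is that the probability of avoiding the earlier boxes is far smaller than this error.

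To obtain a relative error, we use the densification method of Conlon, Fox, and Zhao \cite{CFZ15}. It requires a highly pseudorandom majorant, and constructing one is the main step of the proof. We show that it suffices to discard the boxes indexed by points near a small number of hyperplanes. The remaining condition factors over Weyl chambers. Its pseudorandomness is proved by induction on the dimension (Lemma \ref{lem:chambers}), starting from the expansion theorem of Bourgain and Gamburd \cite{BG08}. The base case is a variant of an estimate used in \cite{MMS}.

\section{Weights on a Random Lattice}\label{sec:weights}

Fix $d\geq3$, $\sigma>1$, and $\gamma\in(\gamma_d,1/2)$. Put $k:=d-1$ and $n:=\log X$, where $X$ is large. Implied constants, and the positive constants $c$ and $C$, may depend on $d,\sigma,\gamma$ and may change from line to line. We write $a\lesssim b$ for $a\leq b(\log n)^{O(1)}$. The symbol $|\cdot|$ denotes the supremum norm, $e_1,\dots,e_d$ is the standard basis, and $\ndiv(q)$ is the number of divisors of $q$. For $s\in\R^d$, we let $e^s$ be the diagonal matrix with entries $e^{s_j}$. Set
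\begin{gather*}
\theta:=n^{-(d-2+\gamma)},\qquad \lambda:=\theta n^k=n^{1-\gamma},\qquad h:=n^{1-\gamma/d},\\
r_1:=n^{3\iota}\lambda^2/h,\qquad r_2:=n^{\iota}\lambda,\qquad r_3:=n^{2\iota}\lambda,
\end{gather*}
where $\iota>0$ is a small constant. Each term in the list
\begin{equation}\label{eq:scales}
1,\quad \lambda r_3/h,\quad r_1,\quad \lambda,\quad r_2,\quad r_3,\quad h,\quad n
\end{equation}
exceeds the preceding one by a positive power of $n$. Moreover,
\begin{equation}\label{eq:gamma}
\theta h^k=\lambda^2/h\qquad\text{and}\qquad\theta r_1^k=n^{1+3k\iota-\gamma/\gamma_d}\leq n^{-c}.
\end{equation}

Let $\mc L$ be the set of lattices $L(N,g)$ with $X/2\leq N\leq 2X$ and all $g_j$ coprime to $N$. There are $\varphi(N)^k$ of them for each $N$. We choose $L\in\mc L$ with probability $\omega(N)/W$, where
$$\omega(N):=\max\{0,1-e^{r_1}|N/X-1|\},\qquad W:=\sum_N\omega(N)\varphi(N)^k\gtrsim e^{-r_1}X^d.$$
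Expectation with respect to this choice is denoted by $\E$.

\begin{lem}\label{lem:first}
Let $T_1,\dots,T_d\geq1$ have product $T\leq X^{3/2}$. The expected number of non-zero $x\in L$ with $|x_j|\leq T_j$ for all $j$ is $\lesssim T/X$.
\end{lem}

\begin{proof}
A vector on a coordinate axis lies in $L$ only if it is divisible by $N$, so such vectors contribute $O(T/X)$. Any other vector in the box has $q:=\gcd(x)\leq X^{3/4}$. Since $N/\varphi(N)\lesssim1$, we may treat $g$ as uniform in $(\Z/N\Z)^d$, and $N$ as uniform on the support of $\omega$. Then $g\cdot x\equiv0$ with probability $\gcd(q,N)/N$, whose mean over $N$ is $O(\ndiv(q)/X)$. The sum of $\ndiv(\gcd(x))$ over the vectors in question is $O(T\sum_a a^{-2})=O(T)$.
\end{proof}

Put $m:=\lfloor\log(\theta X/n^2)\rfloor$ and
$$\Delta:=\{s\in\Z_{\geq0}^d:s_1+\dots+s_d=m\},\qquad B(t,r):=\{s\in\Delta:|s-t|\leq r\}.$$
Let $Y$ be a large fixed power of $n$, and let
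$$\psi(x):=\left(n^2/\Pi(x)\right)^{\sigma}\min\{1,\max\{0,2-|x|/Y\}\}.$$
For any lattice $L\subset\R^d$, any $s\in\Delta$, and any $S\subset\Delta$, define
$$U_s(L):=\sum_{x\in L\setminus\{0\}}\psi(e^{-s}x),\qquad w_s:=e^{-\min\{n,U_s\}},\qquad w_S:=\prod_{s\in S}w_s.$$
We write $Z(S):=\E w_S$.

\begin{lem}\label{lem:weights}
There is $\theta_1$ with $\theta\leq\theta_1\lesssim\theta$ such that $\E(1-w_s)\leq\theta_1$ for all $s\in\Delta$. Moreover, the functions $f=\log w_s$ and $f=w_s$ satisfy
\begin{equation}\label{eq:lip}
|f((1+E)L)-f(L)|\leq n^{O(1)}\max_{i,l}|E_{il}|e^{s_l-s_i}
\end{equation}
for every lattice $L$ and every invertible matrix $1+E$.
\end{lem}

\begin{proof}
We have $1-w_s\leq\sum_{x}\min\{1,\psi(e^{-s}x)\}$. Split the support of $\psi$ into $O((\log n)^d)$ dyadic boxes. By Lemma \ref{lem:first}, a box on which $\Pi\asymp T$ contributes $\lesssim(e^mT/X)\min\{1,(n^2/T)^\sigma\}\leq\theta$.

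The bound \eqref{eq:lip} is trivial unless the maximum is at most $n^{-C}$ and one of the two lattices has $U_s\leq n$. Since $\psi\geq1$ on the unit cube, the image of that lattice under $e^{-s}$ has $O(nY^d)$ points of norm at most $3Y$. The claim follows because $\psi$ is $n^{O(1)}$-Lipschitz.
\end{proof}

\section{Proof of Theorem \ref{thm:error}}\label{sec:sweep}

A \emph{local function} on $B(t,r)$ is a product of at most $n$ factors of the form $w_T$ or $1-w_T$, with $T\subset B(t,r)$. The proof rests on the following independence estimate, which is established in Section \ref{sec:indep}.

\begin{prop}\label{prop:indep}
There is a constant $C_0\geq2$ with the following property. Let $t\in\Delta$, let $r_1\leq r\leq r_1\log n$, and let $F$ be a local function on $B(t,r)$. Let $S\subset\Delta\setminus B(t,C_0r)$ satisfy $|s|\leq|t|$ for all $s\in S$. Then there is a set $S^\circ\subset S$ such that
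\begin{itemize}
\item[$i)$] only $O(n^kr_3/h)$ points of $\Delta$ lie within distance $r_3$ of $S\setminus S^\circ$;
\item[$ii)$] $|\E(Fw_S)-\E(F)Z(S)|\leq e^{-r_1/2}Z(S^\circ)+e^{-cr_2}$.
\end{itemize}
\end{prop}

Fix a total order $\prec$ on $\Delta$ along which $|s|$ is non-decreasing. For a set $S$ of predecessors of $t$, put
$$b_t(S):=1-Z(S\cup\{t\})/Z(S).$$
By \eqref{eq:gamma}, there is a fixed negative power $\kappa$ of $n$ with $\theta_1\#B(t,r_1\log n)\leq\kappa$ for all $t$. Choose a constant $M$ with $\kappa^{(M-1)/4}\leq n^{-d-1}$, and let $R:=C_0^{M+1}r_1$.

\begin{lem}\label{lem:sweep}
For all $t\in\Delta$ and all sets $S,S'$ of predecessors of $t$, we have
\begin{itemize}
\item[$i)$] $b_t(S)\leq3\theta_1$;
\item[$ii)$] $|b_t(S)-b_t(S')|\leq n^{-d}$, provided that $S\cap B(t,R)=S'\cap B(t,R)$.
\end{itemize}
\end{lem}

\begin{proof}
Assume that both claims hold for every $u\prec t$. All sets below consist of predecessors of $t$. We have $Z(S)=\prod_{u\in S}(1-b_u(\{s\in S:s\prec u\}))$, so that $-\log Z(S)\lesssim\lambda$. Comparing two such products gives, for $S'\subset S$,
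\begin{equation}\label{eq:compare}
0\leq\log\frac{Z(S')}{Z(S)}\ll\theta_1\#\{u\in\Delta:\operatorname{dist}(u,S\setminus S')\leq R\}+n^{-1}.
\end{equation}
In particular, $Z(S\setminus B(t,R))\leq2Z(S)$. In the setting of Proposition \ref{prop:indep}, we also get $\log(Z(S^\circ)/Z(S))\lesssim\lambda r_3/h$. By \eqref{eq:scales}, the conclusion of that proposition becomes
\begin{equation}\label{eq:relative}
|\E(Fw_S)-\E(F)Z(S)|\leq e^{-r_1/3}Z(S).
\end{equation}
Put $B_{-1}:=\emptyset$ and $B_i:=B(t,C_0^ir_1)$ for $i\geq0$. Then
$$b_t(S)Z(S)\leq\E\big((1-w_t)w_{S\setminus B_1}\big)\leq2(\theta_1+e^{-r_1/3})Z(S),$$
which proves $i)$.

For $ii)$, let $T_l:=S\cap B_l\setminus B_{l-1}$ and $D_{ij}:=\prod_{i<l<j}(w_{T_l}-1)$, where $-1\leq i<j\leq M+1$. We claim that
\begin{equation}\label{eq:Dij}
\E|D_{ij}|\ll\kappa^{(j-i-1)/2}.
\end{equation}
This is clear if there are at most two factors, since $\E(1-w_{T_l})\leq\kappa$. Otherwise, discard the factor with $l=j-2$ and apply \eqref{eq:relative} to the set $T_{j-1}$. This gives $\E|D_{ij}|\leq\kappa\,\E|D_{i,j-2}|+e^{-r_1/3}$, and \eqref{eq:Dij} follows by induction.

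Writing $w_{T_l}=1+(w_{T_l}-1)$ for $l=i+1,i+2,\dots$ in turn, we find that
\begin{equation}\label{eq:expand}
w_{S\setminus B_i}=\sum_{j=i+1}^MD_{ij}w_{S\setminus B_j}+D_{i,M+1}w_{S\setminus B_M}.
\end{equation}
The last term is at most $|D_{i,M+1}|w_{S\setminus B_{M+1}}$ in absolute value. Let $z_i:=Z(S\setminus B_i)/Z(S)\in[1,2]$. By \eqref{eq:relative} and \eqref{eq:Dij},
$$z_i=z_{i+1}+\sum_{j=i+2}^M\E(D_{ij})z_j+O(\kappa^{(M-i)/2})\qquad(-1\leq i<M).$$
The corresponding ratios $z_i'$ for $S'$ satisfy the same relations, with the same coefficients, and $z_{-1}=z'_{-1}=1$. Let $\Xi:=\max_{j\leq M}\kappa^{(j-M)/4}|z_j-z_j'|$. Subtracting the two relations and solving for $z_{i+1}-z_{i+1}'$, we obtain $\Xi\ll\kappa^{1/4}\Xi+1$. Hence $|z_j-z_j'|\ll\kappa^{(M-j)/4}$.

Finally, multiply the case $i=0$ of \eqref{eq:expand} by $(1-w_t)w_{T_0}$. This yields $b_t(S)=\sum_{j=1}^Mc_jz_j+O(\kappa^{M/2})$, with coefficients $c_j\ll\kappa^{(j-1)/2}$ that are the same for $S$ and $S'$. Thus $b_t(S)-b_t(S')\ll\kappa^{(M-1)/4}\leq n^{-d-1}$.
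\end{proof}

Lemma \ref{lem:sweep} gives $-\log Z(\Delta)\lesssim\lambda$. Since $\lambda=n^{1-\gamma}$, there is a lattice $L=L(N,g)$, with $\omega(N)>0$, for which $U_s(L)<n$ for all $s$ and
\begin{equation}\label{eq:budget}
\sum_{s\in\Delta}U_s(L)\lesssim\lambda.
\end{equation}
Let $x\in L\setminus\{0\}$. If $\Pi(x)\leq e^m$, then some $s\in\Delta$ has $s_j\geq\lfloor\log x_j^+\rfloor$ for all $j$. This gives $U_s(L)\gg n^{2\sigma}$, which is impossible. Thus $\varrho(N,g)>e^m$.

If $e^m<\Pi(x)\leq e^{m-d}Y$, choose $s\in\Delta$ with $s_j\leq\lceil\log x_j^+\rceil$ for all $j$. Then $\Pi(e^{-s}x)\leq e^{d-m}\Pi(x)\leq Y$, whence $\psi(e^{-s}x)\gg(\theta X/\Pi(x))^\sigma$. By \eqref{eq:budget}, these vectors contribute $\lesssim\lambda(\theta X)^{-\sigma}$ to $P_\sigma(N,g)$.

For $T\geq e^m$, the cross $\{\Pi(x)\leq T\}$ is covered by $O(Te^{-m}(\log T)^k)$ boxes of volume $e^m$ with sides at least $1$. Each contains at most one point of $L$. The remaining vectors therefore contribute $O(e^{-m\sigma}Y^{1-\sigma}n^k)$, which is at most $(\theta X)^{-\sigma}$ if $Y$ is a large enough power of $n$. We conclude that
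$$P_\sigma(N,g)\lesssim X^{-\sigma}n^{\sigma(d-2+\gamma)+1-\gamma}.$$
The exponent of $n$ is the one in Theorem \ref{thm:error}, and it is strictly increasing in $\gamma$. A small decrease of $\gamma$ absorbs the power of $\log n$ and completes the proof.

\section{Proof of Proposition \ref{prop:indep}}\label{sec:indep}

\subsection{Regular Functions and Uniform Functions}

For $L=L(N,g)\in\mc L$ and $1\leq j\leq d$, let $\alpha^j(L):=(g_i\bar g_j/N)_{i\neq j}\in\T^k$, where $\bar g_j$ is the inverse of $g_j$ modulo $N$. For $\alpha=(\alpha_i)_{i\neq j}\in\T^k$, put
$$L^j_\alpha:=\Big\{x\in\R^d:x_i\in\Z\text{ for }i\neq j,\ \ x_j/X+\sum_{i\neq j}\alpha_ix_i\in\Z\Big\}.$$
Thus $L^j_{\alpha^j(L)}$ is obtained from $L$ by multiplying the $j$-th coordinate by $X/N$.

Each $p\in\R^d$ divides $\R^d$ into the $d$ cones
$$\Omega_j(p):=\{s:s_j-p_j\geq s_l-p_l\text{ for all }l\}.$$
We call $\phi:\mc L\to[-1,1]$ \emph{$j$-regular at $p$} if
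$$|\phi((1+E)L)-\phi(L)|\leq n^{O(1)}\max_l|E_{jl}|e^{p_l-p_j}$$
whenever $E$ is supported on row $j$ and both lattices lie in $\mc L$. A product of $n^{O(1)}$ such functions is again $j$-regular. Note that if $(1+E)L$ has index $N'$ and $E_{jj}>-1$, then this change of lattice subtracts $(E_{jl}/N')_{l\neq j}$ from $\alpha^j$. Hence, by \eqref{eq:lip}, both $w_s(L)$ and $w_s(L^j_{\alpha^j(L)})$ are $j$-regular at $p$ when $s\in\Omega_j(p)$.

The next definitions and lemmas single out the last coordinate. By symmetry, they apply to any other coordinate as well.

Let $Q=(Q_1,\dots,Q_k)\in[1,+\infty)^k$ and $V:=Q_1\dotsm Q_k$. Let $\Lambda\subset\R^d$ be a unimodular lattice, with dual $\Lambda^*$. For $v=(v_1,\dots,v_k)\in\Lambda^k$ we always write $u_j:=v_j/Q_j$. The \emph{cell} $\mc C$ is the set of $v\in\Lambda^k$ with $|u_j-e_j|\leq1/(4d)$ for all $j$. We call a tuple \emph{primitive} if it extends to a basis of $\Lambda$, and we let $\sum^*$ denote summation over the primitive $v\in\mc C$. For such $v$ there is a unique $\alpha=\alpha(v)\in\T^k$ such that $\Lambda$ equals
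$$\Lambda(v,\alpha):=\Z v_1+\dots+\Z v_k+\Z\Big(\sum_j\alpha_jv_j+\frac{e_d}{\det(v,e_d)}\Big).$$
Define the unimodular lattices
\begin{align*}
y_Q(\alpha)&:=\{(x_1/Q_1,\dots,x_k/Q_k,V(a-\alpha\cdot x)):x\in\Z^k,\ a\in\Z\},\\
y(u)&:=\{(u_1\cdot\xi,\dots,u_k\cdot\xi,\xi_d/\det(u,e_d)):\xi\in\Lambda^*\}.
\end{align*}
Then $y_Q(\alpha(v))=y(u)$. If $\sum_ip_i=n$ and $Q_j=e^{p_j}$, we also have $L^d_\alpha=e^py_Q(\alpha)$. The Haar measure on $\SL_d(\R)$ is $d\alpha\,dv$ in the coordinates above, and $\SL_d(\Z)$ is transitive on primitive $k$-tuples. With this normalisation, unfolding gives
\begin{equation}\label{eq:unfold}
\int\sum_{v\in\Lambda^k\text{ primitive}}f(\Lambda,v)\,d\Lambda=\int_{(\R^d)^k}\int_{\T^k}f(\Lambda(v,\alpha),v)\,d\alpha\,dv.
\end{equation}

A lattice is \emph{$r$-bounded} if it has no non-zero vector shorter than $e^{-r}$. If a unimodular lattice is $r$-bounded, with $r\geq1$, then its dual is $O(r)$-bounded and its covering radius is $e^{O(r)}$.

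\begin{definition}
A \emph{test of level $r$} is a product $\phi_1\dotsm\phi_k$ of functions $\phi_j:\mc C\to[-1,1]$, where $\phi_j$ is $e^r$-Lipschitz in $u_j$ and arbitrary in the other variables. A function $\Phi:\T^k\to[-1,1]$ is \emph{$r$-uniform at $Q$ with mean $\delta$} if
\begin{itemize}
\item[$i)$] $\Phi$ changes by $O(e^{-r})$ when each $\alpha_i$ changes by $O(1/(VQ_i))$;
\item[$ii)$] $|\sum^*(\Phi(\alpha(v))-\delta)\phi(v)|\leq e^{-r}V^d$ for every $r$-bounded $\Lambda$ and every test $\phi$ of level $r$.
\end{itemize}
If $\sum_ip_i=n$ and $Q_j=e^{p_j}$, we also say that $\Phi$ is $r$-uniform \emph{at $p$}.
\end{definition}

To relate these notions, take such a point $p$, a primitive $v\in\mc C$, and a further vector $v_d\in\Lambda$ with $N:=\det(v,v_d)\in[X/2,2X]$. The lattice
$$L_{v,v_d}:=\{(v_1\cdot\xi,\dots,v_d\cdot\xi):\xi\in\Lambda^*\}\subset\Z^d$$
has index $N$. It lies in $\mc L$ exactly when any $k$ of the vectors $v_1,\dots,v_d$ form a primitive tuple. In that case
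\begin{equation}\label{eq:alphas}
\alpha(v)=\alpha^d(L_{v,v_d})+\frac bN,\qquad\text{where }v_d=\sum_{i\leq k}b_iv_i+\frac{Ne_d}{\det(v,e_d)}.
\end{equation}
Now fix $v_d$ with $|v_d|\ll e^{p_d}$, and let $\phi_j$ be $j$-regular at $p$ for $j\leq k$. Then
\begin{equation}\label{eq:test}
v\mapsto\omega(N)\,(1_{\mc L}\phi_1\dotsm\phi_k)(L_{v,v_d})
\end{equation}
agrees on primitive tuples with a test of level $2r_1$. Indeed, $\phi_j$ is $n^{O(1)}$-Lipschitz in $u_j$ where it is defined, and it extends with the same constant. The primitivity of the tuple omitting $v_j$ does not depend on $v_j$, and $\omega(N)$ is $O(e^{r_1})$-Lipschitz in $u$.

\begin{lem}\label{lem:transfer}
Let $\sum_ip_i=n$ and $Cr_1\leq r\leq\min_ip_i$. Let $\Phi$ be $r$-uniform at $p$ with mean $\delta\in[-1,1]$, and let $\phi_j$ be $j$-regular at $p$ for $j\leq k$. Then
$$\E\big((\Phi(\alpha^d(L))-\delta)\phi_1\dotsm\phi_k\big)\ll e^{-cr}.$$
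\end{lem}

\begin{proof}
Let $\beta\geq0$ be a smooth function of integral $1$ on $\SL_d(\R)$, supported near the identity. Sublattices of $\Z^d$ correspond to integer matrices of positive determinant modulo $\SL_d(\Z)$. Hence, for any function $f$ supported on $\mc L$,
$$W\,\E f=\int\sum_{v,v_d}\omega(N)\,\beta\big((X/N)^{1/d}\mathbf u\big)f(L_{v,v_d})\,d\Lambda,$$
where $\mathbf u$ is the matrix with rows $e^{-p_i}v_i$. Let $\varepsilon>0$ be a small constant. If $\Lambda$ is not $\varepsilon r$-bounded, then $e^{-p}L_{v,v_d}=\mathbf u\Lambda^*$ has a non-zero vector of length $O(e^{-\varepsilon r/k})$. By Lemma \ref{lem:first}, such $\Lambda$ contribute $O(e^{-cr})$ to the expectation. For every other $\Lambda$ there are $O(e^{dp_d})$ choices of $v_d$. For each of them, \eqref{eq:alphas}, \eqref{eq:test}, and uniformity bound the sum over $v$ by $O(e^{-r}V^d)$. The total is $O(e^{-r}X^d/W)=O(e^{-r/2})$.
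\end{proof}

\subsection{Two Families of Uniform Functions}

Our source of uniform functions is the following criterion, proved in Section \ref{sec:crit}. Let $r\geq r_1$ and $Q_0\geq e^r$. Let $A_1,\dots,A_k\geq r$ satisfy $|A_i-A_j|\geq r$ for $i\neq j$. Let $\{1,\dots,k\}=I\sqcup J$, and suppose that $Q_1,\dots,Q_k\leq X$ satisfy
$$Q_j=Q_0e^{A_j}\quad(j\in J),\qquad Q_j\geq Q_0e^{A_j}\quad(j\in I).$$
Let $\mc X_J$ be the set of unimodular lattices whose projection to the coordinates in $J$ is $\prod_{j\in J}Q_j^{-1}\Z$. We call a product $\phi_1\dotsm\phi_k$ of functions $\mc C\to[-1,1]$ \emph{admissible} if each $\phi_j$ changes by $O(e^{-r/2})$ when $u_j$ is replaced, within $\mc C$, by
\begin{equation}\label{eq:moves}
u_j+O(e^{-A_j})\qquad\text{or}\qquad u_j\pm e^{A_l-A_j}u_l+O(e^{-A_j})\quad(A_l<A_j).
\end{equation}
In particular, every test of level $r/2$ is admissible.

\begin{prop}\label{prop:crit}
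Let $\Psi=\prod_\pi\Psi_\pi$, where $\pi$ runs over the orderings of $\{1,\dots,k\}$ and each $\Psi_\pi:\mc X_J\to[0,1]$ is measurable. Assume that $\Psi_\pi$ changes by $O(e^{-r})$ between any two lattices of $\mc X_J$ related by one of the following linear maps:
\begin{itemize}
\item[$a)$] $y_d\mapsto y_d+\sum_{i\leq k}\beta_iy_i$, with $\beta_i=O(e^{A_i})$;
\item[$b)$] $y_j\mapsto y_j\pm e^{A_i-A_j}y_i$, where $j$ precedes $i$ in $\pi$;
\item[$c)$] $1+E$, where $E$ is supported on rows $j$ and $d$ for some $j\in I$, and has entries $O(e^{r-A_j}/Q_0)$.
\end{itemize}
Then there is $\delta\in[0,1]$ such that, for every $cr$-bounded $\Lambda$ and every admissible $\phi$,
$$\psum_v(\Psi(y(u))-\delta)\phi(v)\ll e^{-cr}V^d.$$
In particular, $\Psi\circ y_Q$ is $cr$-uniform at $Q$.
\end{prop}

We apply this twice. Given $p$ and $s$, put $a_j(s):=(p_j-s_j)-(p_d-s_d)$. Thus $a_d=0$, and $\Omega_d(p)$ is the set where all $a_j\geq0$. By \eqref{eq:lip}, replacing $y$ with $(1+E)y$ changes $w_s(e^py)$ by at most
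\begin{equation}\label{eq:depth}
n^{O(1)}\max_{i,l}|E_{il}|e^{a_i(s)-a_l(s)}.
\end{equation}
The first application provides our majorants.

\begin{lem}\label{lem:majorant}
Suppose that $\sum_ip_i=n$, that all $p_i\geq2h/3$, and that $|p_i-p_j|\geq r_3$ for $i\neq j$. There is a set $\Gamma\subset\Delta\cap\Omega_d(p)$ such that
\begin{itemize}
\item[$i)$] $(\Delta\cap\Omega_d(p))\setminus\Gamma$ lies within distance $O(r_3)$ of a union of $O(n/h)$ hyperplanes of the form $s_i-s_j=\mathrm{const}$;
\item[$ii)$] for every $S\subset\Gamma$, the function $\alpha\mapsto w_S(L^d_\alpha)$ is $cr_3$-uniform at $p$, with mean in $[0,1]$.
\end{itemize}
\end{lem}

\begin{proof}
For $j\leq k$, let $\mc A_j$ consist of $p_j-h/2$ and all smaller numbers in $c_j+(h/4)\Z_{\geq0}$. Here we choose $c_j\in[r_3,Cr_3]$ so that elements of different sets $\mc A_j$ are at least $r_3$ apart. Put $\mc A_d:=\{0\}$. Let $\Gamma$ be the set of $s\in\Delta$ with $a_j(s)\geq c_j$ for all $j\leq k$ and
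$$\operatorname{dist}\big(a_i(s)-a_j(s),\mc A_i-\mc A_j\big)\geq r_3\qquad(1\leq i<j\leq d).$$
Each difference set has $O(n/h)$ elements, so $i)$ holds.

The \emph{type} of $s\in\Gamma$ is the vector $A=(A_1,\dots,A_k)$, where $A_j$ is the largest element of $\mc A_j$ below $a_j(s)$. Let $S_A$ be the set of points of $S$ of type $A$. Consider the sum $\sum^*w_S(e^py(u))\phi(v)$, where $\phi$ is a test of level $cr_3$. We replace the factors $w_{S_A}$ by constants one at a time, in decreasing order of $A_1+\dots+A_k$. For the type $A$ we use Proposition \ref{prop:crit} with
$$r:=r_3/(2k),\qquad Q_0:=e^{h/2},\qquad J:=\{j:A_j=p_j-h/2\}.$$

Assign to $s\in S_A$ the ordering in which the numbers $a_j(s)-A_j$ increase. These numbers are at least $r_3$ and at least $r_3$ apart. For $j\in I$ they are at most $h/4$. By \eqref{eq:depth}, these three facts give $a)$, $b)$, and $c)$ respectively.

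A point $s$ whose type $A'\neq A$ has not yet been treated has $A'_j<A_j$ for some $j$. Hence $\min_j(a_j(s)-A_j)\leq-r_3$. Let $o_j\in\{1,\dots,k\}$ be the position of $A_j$ when the coordinates of $A$ are listed in increasing order. Assign $s$ to an index $j$ that minimises $a_j(s)-A_j+o_jr$. Then
$$a_j(s)-A_j\leq-r,\qquad a_j(s)-A_j\leq a_l(s)-A_l-r\quad(A_l<A_j).$$
By \eqref{eq:depth}, the moves \eqref{eq:moves} for this $j$ change $w_s(e^py(u))$ by at most $n^{O(1)}e^{-r}$. Thus the product of $\phi$ with the untreated factors is admissible.

Each of the $O(n^k)$ replacements therefore costs $O(e^{-cr_3}V^d)$, and the constants obtained do not depend on $\Lambda$ or $\phi$. The first condition in the definition of uniformity follows from \eqref{eq:depth}, since $a_j(s)\geq r_3$ for $j\leq k$.
\end{proof}

The second application concerns local functions. Write $\tilde F(L):=F(L^d_{\alpha^d(L)})$.

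\begin{lem}\label{lem:local}
Fix $C_1\geq1$. Let $t$, $r$, and $F$ be as in Proposition \ref{prop:indep}, with $t_d=|t|$. There is a point $p$, with $|p-t|\ll_{C_1}r$, such that
$$\E\big((\tilde F-\E\tilde F)\phi_1\dotsm\phi_k\big)\ll e^{-C_1r}$$
whenever $\phi_j$ is $j$-regular at $p$ for all $j\leq k$.
\end{lem}

\begin{proof}
We use three scales $r'$, $r'':=C_2r'$, and $R':=C_3r''$, where $C_2$ and $C_3$ are large constants. By the pigeonhole principle, we may choose $r\leq r'\ll r$ so that no $t_j$ lies in $(r',dR')$. Let $J:=\{j\leq k:t_j\leq r'\}$ and $Q_0:=e^{R'}$. Put
\begin{align*}
A_j&:=2jr'',& p_j&:=R'+A_j&&(j\in J),\\
A_j&:=(d-\tfrac12)R'+2jr'',& p_j&:=t_j+R'&&(j\in I),
\end{align*}
and determine $p_d$ by $\sum_ip_i=n$. These data satisfy the assumptions preceding Proposition \ref{prop:crit}, with $r''$ in place of $r$. Moreover, $p_d\gg n$, since $t_d\geq m/d$. We have $a_j(t)=dR'+O(r'')$ for all $j\leq k$, and $a_j(t)$ is the same for all $j\in I$. It follows that, for large $C_3$, all maps $1+E$ of type $a)$ or $c)$, and those of type $b)$ with $j\in I$, satisfy
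\begin{equation}\label{eq:small}
\max_{i,l}|E_{il}|e^{a_i(t)-a_l(t)}\leq e^{-2r''},
\end{equation}
provided that the ordering begins with the elements of $I$ in decreasing order.

The function $F$ satisfies \eqref{eq:lip} with $s=t$ and with $e^{3r}$ in place of $n^{O(1)}$. If $J=\emptyset$, Proposition \ref{prop:crit} therefore shows that $F(L^d_\alpha)$ is $cr''$-uniform at $p$.

Suppose that $J\neq\emptyset$. For $y\in\mc X_J$, consider the slices
$$z_0:=e^{p-t}y\cap\{x_J=0\},\qquad z_j:=e^{p-t}y\cap\{x_J=e^{-t_j}e_j\}\quad(j\in J),$$
where $x_J$ is the projection of $x$ to the coordinates in $J$. We view them as subsets of $\R^{d-|J|}$. Then $z_0$ is a lattice of fixed covolume $e^{O(r')}$, each $z_j$ is a coset of $z_0$, and the slices generate $e^{p-t}y$. Give the space of affine lattices of this covolume the metric induced by a right-invariant Riemannian metric on the special affine group.

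Suppose that $z_0$ is $(C_1+1)r'$-bounded. Then each $z_j$ has a point of length $e^{O(r')}$. Hence, if all the $z_j$ move by at most a small amount $\zeta$, the lattice $e^{p-t}y$ changes by a linear map within $e^{O(r')}\zeta$ of the identity. Take $\zeta=e^{-Cr'}$, with $C$ large in terms of $C_1$. The relevant compact set of affine lattices is covered by $e^{O(r')}$ balls of radius $\zeta$. Choose a subordinate partition of unity $(\chi_i)$ on this set, with Lipschitz constants $e^{O(r')}$ and with $\sum_i\chi_i\leq1$ everywhere. We obtain
$$F(e^py)=\sum_{(i_j)}c_{(i_j)}\prod_{j\in J}\chi_{i_j}(z_j)+O(e^{-C_1r'}),$$
with $e^{O(r')}$ coefficients in $[0,1]$. If $z_0$ is not $(C_1+1)r'$-bounded, the error is at most $1$. For $e^py=L^d_{\alpha^d(L)}$, this happens with probability $O(e^{-C_1r'})$, by Lemma \ref{lem:first}. The constants in these estimates do not depend on $C_2$.

Attach the factor $\chi_{i_j}(z_j)$ to an ordering that lists $I$ in decreasing order, then $j$, and then the rest of $J$. The maps of type $b)$ that alter a coordinate in $J$ leave $z_j$ unchanged. By \eqref{eq:small}, all the other maps move it by $O(e^{-2r''})$. Thus each product is $cr''$-uniform at $p$.

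In both cases, Lemma \ref{lem:transfer} and a large choice of $C_2$ prove the claim with some constant in place of $\E\tilde F$. Taking all $\phi_j=1$ shows that this constant is $\E\tilde F+O(e^{-C_1r})$.
\end{proof}

\subsection{Completion of the Proof}

We may assume that $t_d=|t|$. We call a quantity \emph{negligible} if it is $O(e^{-cr_2})$. Apply Lemma \ref{lem:local} with $C_1=3\cdot2^k$ to obtain a point $p$. Every $s\in\Delta\cap\Omega_d(p)$ with $s_d\leq t_d$ satisfies $s_i\leq t_i+O(r)$ for all $i$, and hence $|s-t|\ll r$. We choose $C_0$ so large that this forces $S\cap\Omega_d(p)=\emptyset$.

Define $q$ by $q_i:=t_i+h$ for $i\leq k$ and $\sum_iq_i=n$. For $j\leq k$, choose
$$p^j=q+Cr_3\big(de_j-(1,\dots,1)\big)+O(r_3)$$
with coordinates that sum to $n$ and are at least $r_3$ apart. The implied constant is independent of $C$. For large $C$, we therefore have
\begin{equation}\label{eq:nested}
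p^j_j-p^j_l\geq p'_j-p'_l+r_3\qquad\text{for }l\neq j\text{ and }p'\in\{p\}\cup\{p^i:i\neq j\}.
\end{equation}
In particular, $\Omega_j(p^j)\subset\Omega_j(p')$, and the cones $\Omega_j(p^j)$ are disjoint. Also, $B(t,r)\subset\Omega_d(p^j)$ for all $j$.

Let $\Gamma_j\subset\Omega_j(p^j)$ be given by Lemma \ref{lem:majorant} for the $j$-th coordinate. Put
$$S_j:=S\cap\Omega_j(p^j),\qquad S_0:=S\setminus\bigcup_{j=1}^kS_j,\qquad S^\circ:=S\cap\bigcup_{j=1}^k\Gamma_j.$$
The points of $S\cap\Omega_d(q)$ lie within $O(h)$ of $t$. All other points of $S\setminus S^\circ$ lie within $O(r_3)$ of $O(n/h)$ hyperplanes. Since $h^k\leq n^kr_3/h$ by \eqref{eq:gamma}, part $i)$ follows.

For part $ii)$, define
$$f_j(\alpha):=w_{S_j}(L^j_\alpha),\qquad\nu_j(\alpha):=w_{S\cap\Gamma_j}(L^j_\alpha).$$
Then $0\leq f_j\leq\nu_j\leq1$, and $\nu_j$ is $cr_3$-uniform at $p^j$ with some mean $\delta_j$. Put $D_l:=\delta_1\dotsm\delta_l$. We use the same symbols for the functions $f_j(\alpha^j(L))$ and $\nu_j(\alpha^j(L))$ on $\mc L$. Since $|N/X-1|\leq e^{-r_1}$, the bound \eqref{eq:lip} gives
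\begin{equation}\label{eq:rescale}
w_{S_j}=(1+O(n^Ce^{-r_1}))f_j,\qquad F=\tilde F+O(n^Ce^{-r_1}),
\end{equation}
and similarly for $\nu_j$. Applying Lemma \ref{lem:transfer} to $\nu_1,\dots,\nu_k$ in turn, we obtain
\begin{equation}\label{eq:Dk}
D_k\leq2Z(S^\circ)+O(e^{-cr_3}).
\end{equation}

Let $\chi_j(L)\in[0,1]$ be a $1$-Lipschitz function of the logarithm of the first minimum of $e^{-p^j}L$. We choose it to equal $1$ if this lattice is $r_2$-bounded, and $0$ if it is not $(r_2+1)$-bounded. It satisfies \eqref{eq:lip} with $s=p^j$, and $\E(1-\chi_j)$ is negligible by Lemma \ref{lem:first}. Let $K_j$ be the probability density on $\T^k$ that is a product of tent functions of half-widths
$$X^{-1}\exp(p^j_j-p^j_i-r_2)\qquad(i\neq j).$$
By \eqref{eq:lip}, $f_j-K_j*f_j$ is uniformly negligible. By \eqref{eq:nested}, if $|g|\leq1$, then $(K_j*g)(\alpha^j(L))$ is $j$-regular at $p$ and at $p^i$ for all $i\neq j$.

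For $0\leq l\leq k$, set
$$\mc E_l:=\sup\Big|\E\Big((\tilde F-\E\tilde F)\,w_{S_0}\prod_{j\leq k}\chi_j\prod_{j\leq l}f_j\prod_{j>l}(K_j*g_j)(\alpha^j(L))\Big)\Big|,$$
where the supremum is over all measurable $g_j:\T^k\to[-1,1]$. Lemma \ref{lem:local} gives $\mc E_0\ll e^{-C_1r_1}$. We claim that
\begin{equation}\label{eq:densify}
\mc E_l^2\ll e^{2r_1}\delta_l^2D_{l-1}\mc E_{l-1}+e^{-cr_2}\qquad(1\leq l\leq k).
\end{equation}
By induction, \eqref{eq:densify} gives $\mc E_k\ll e^{2r_1}\mc E_0^{1/2^k}D_k+e^{-cr_2}\ll e^{-r_1}D_k+e^{-cr_2}$. Together with \eqref{eq:rescale}, \eqref{eq:Dk}, and $Z(S)\leq Z(S^\circ)$, this proves part $ii)$.

To prove \eqref{eq:densify}, fix $g_{l+1},\dots,g_k$, and let $G$ be the product of all the factors in the definition of $\mc E_l$ other than $f_l$. It is a product of functions that are $i$-regular at $p^l$, with $i\in\{1,\dots,d\}\setminus\{l\}$. For a function $H$ on $\mc L$, define
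$$\tau_H(\alpha):=\E\big(H(L)K_l(\alpha-\alpha^l(L))\big).$$
Then $\E(f_lG)=\int f_l\tau_G$, up to a negligible error. Let $\mc Y$ be the set where $\tau_{\chi_l}\neq0$. The function $\tau_G$ vanishes outside $\mc Y$.

We first estimate $\tau_{\chi_l}$ and $\tau_G$ on the cell at $p^l$. In this paragraph we relabel the coordinates so that $l$ becomes $d$, and we write $p$ for $p^l$. If $\alpha(v)\in\mc Y$ for some primitive $v\in\mc C$, then $\Lambda$ is $Cr_2$-bounded. For such $\Lambda$, formula \eqref{eq:alphas} gives
$$\tau_G(\alpha(v))=\frac1W\sum_{v_d}\omega(N)\,(1_{\mc L}G)(L_{v,v_d})\,K_l(b/N),$$
where $K_l$ is now viewed as a compactly supported function on $\R^k$. For each $v$, the sum has $O(e^{dp_d-kr_2})$ terms, all with $|v_d|\ll e^{p_d}$, while $K_l(0)=X^de^{kr_2-dp_d}$. The same formula for $\chi_l$ shows that
\begin{equation}\label{eq:tauchi}
\tau_{\chi_l}\ll X^d/W,\qquad\text{so that}\qquad\tau_{\chi_l}\leq e^{2r_1}.
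\end{equation}
For fixed $v_d$, the function $K_l(b/N)/K_l(0)$ is $O(e^{r_2})$-Lipschitz in $u$. By \eqref{eq:test}, $\tau_G(\alpha(v))$ is therefore $e^{O(r_2)}$ times an average of tests of level $O(r_2)$, and the same holds for its square. We now use the uniformity of $\nu_l$ and integrate over $\Lambda$ by means of \eqref{eq:unfold}. Since $r_2=o(r_3)$, this gives
\begin{equation}\label{eq:removenu}
\int\nu_l\tau_G^2=\delta_l\int\tau_G^2+O(e^{-cr_3}),\qquad\int_{\mc Y}\nu_l\leq\delta_l+O(e^{-cr_3}).
\end{equation}

Next, we have $|\tau_G|\leq\tau_H$, where $H:=\chi_l\nu_1\dotsm\nu_{l-1}$. For any $|g|\leq1$,
$$\int g\,(\tau_H-D_{l-1}\tau_{\chi_l})=\E\big(\chi_l\cdot(K_l*g)(\alpha^l(L))\cdot(\nu_1\dotsm\nu_{l-1}-D_{l-1})\big).$$
This is $O(e^{-cr_3})$, by Lemma \ref{lem:transfer} applied to $\nu_1,\dots,\nu_{l-1}$ in turn. In view of \eqref{eq:tauchi}, we can therefore write $\tau_G=e^{2r_1}D_{l-1}g_l+\tau'$, with $|g_l|\leq1$ and $\int|\tau'|\ll e^{-cr_3}$. Hence
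$$\int\tau_G^2\leq e^{2r_1}D_{l-1}\Big|\int g_l\tau_G\Big|+O(e^{-cr_3})\leq e^{2r_1}D_{l-1}\mc E_{l-1}+O(e^{-cr_3}).$$
Finally, $|\int f_l\tau_G|^2\leq\int_{\mc Y}\nu_l\cdot\int\nu_l\tau_G^2$ by the Cauchy--Schwarz inequality. Together with \eqref{eq:removenu}, this proves \eqref{eq:densify}.

\section{Proof of Proposition \ref{prop:crit}}\label{sec:crit}

The proposition is deduced from a statement over a finite field. Let $P$ be a prime, and write $x=(x_0,\dots,x_k)$ for elements of $\F_P^{k+1}$. Given an integer $D\geq1$ and $\eta>0$, we call a function \emph{$(i,j)$-stable} if it changes by at most $\eta$ under $x_i\mapsto x_i+Dx_j$. We refer to $D$ as the step and to $\eta$ as the error. From now on, $\E$ denotes the uniform average over the finite field variables.

\begin{lem}\label{lem:chambers}
Let $k\geq1$. For each ordering $\pi$ of $\{0,\dots,k\}$ that begins with $0$, let $\Phi_\pi:\F_P^{k+1}\to[-1,1]$ be $(i,j)$-stable whenever $j$ precedes $i$ in $\pi$. For $1\leq j\leq k$, let $\phi_j:\F_P^{k+1}\to[-1,1]$ be $(i,j)$-stable for all $i<j$. Put $\Phi:=\prod_\pi\Phi_\pi$. Then
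$$\E\big((\Phi-\E\Phi)\phi_1\dotsm\phi_k\big)\ll D^C(\eta+1/P)^c,$$
where all constants depend only on $k$.
\end{lem}

We prove Lemma \ref{lem:chambers} in Section \ref{sec:finite}.

Turning to the proposition, we first multiply each $\phi_j$ by an $O(e^{r/2})$-Lipschitz cutoff in $u_j$ that vanishes on the boundary of the cell. This changes the sum by $O(e^{-r/2}V^d)$. We may then extend the $\phi_j$ by zero, and the admissibility condition holds on all of $\Lambda^k$.

\subsection{The Case $I=\emptyset$}

Relabel the indices so that $A_1<\dots<A_k$. Put $\Phi:=\Psi\circ y_Q$ and $\delta:=\int\Phi$. By $a)$, each factor of $\Phi$ changes by $O(e^{-r})$ when $\alpha$ changes by $O(1/(VQ_0))$. By $b)$, the factor indexed by $\pi$ changes by $O(e^{-r})$ under $\alpha_i\mapsto\alpha_i+\alpha_j$, whenever $j$ precedes $i$.

Let $0<\varepsilon<1/12$ be a small constant. Choose an $O(e^{\varepsilon r})$-Lipschitz function $\beta:\SL_d(\R)\to[0,1]$, supported on the ball of radius $e^{-\varepsilon r}$ about the identity and equal to $1$ on the ball of half that radius. If $c$ is small in terms of $\varepsilon$, the map $g\mapsto g\Lambda$ is injective on the ball of radius $2e^{-\varepsilon r}$. Define
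$$\tilde\phi_j(g\Lambda,gv):=\beta(g)\phi_j(v)$$
for $g$ in this ball, and let $\tilde\phi_j$ vanish for all other lattices. Passing from $(\Lambda,v)$ to $(g\Lambda,gv)$ changes $\alpha_i(v)$ by $O(1/(VQ_i))$. By \eqref{eq:unfold}, the sum to be estimated is therefore
\begin{equation}\label{eq:thicken}
\Big(\int\beta^k\Big)^{-1}\iint(\Phi(\alpha)-\delta)\prod_j\tilde\phi_j(\Lambda(w,\alpha),w)\,d\alpha\,dw+O(e^{-r}V^d).
\end{equation}
Here $w$ ranges over a set of volume $O(V^d)$, and $\int\beta^k\gg e^{-d^2\varepsilon r}$. It suffices to bound the integral over $\alpha$, for each fixed $w$, by $O(e^{-c_0r})$ with $c_0>0$ independent of $\varepsilon$.

We first replace this integral by a finite average. Let $f$ be any one of the functions $\Phi$, $\prod_j\tilde\phi_j(\Lambda(w,\cdot),w)$, and their product. Adding $\xi$ to $\alpha_i$ moves $\Lambda(w,\alpha)$ by a matrix that fixes $w$ and is within $O(|\xi|VQ_i)$ of the identity. Hence $f$ changes by $O(e^{-r/4})$ when each $\alpha_i$ changes by at most $e^{-r/3}/(VQ_i)$. It follows that $f$ is uniformly within $O(e^{-r/6})$ of its Fej\'er mean of degrees $\lceil e^{r/2}VQ_i\rceil$.

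Let $P$ range over the primes in $[VQ_0,2VQ_0]$. For each $P$, the Fej\'er mean has $O(e^{kr/2}VQ_0^{-k})=O(V)$ frequencies divisible by $P$. Each non-zero frequency is divisible by $O(1)$ of these primes. By Parseval's identity and the Cauchy--Schwarz inequality, the mean over $P$ of
$$\Big|P^{-k}\sum_{a\bmod P}f(a/P)-\int f\Big|$$
is $O(e^{-r/6}+nQ_0^{-1/2})=O(e^{-r/6})$.

Now fix $P$ and put $w_0:=Pe_d/\det(w,e_d)$, so that $|w_0|\asymp Q_0$. For non-zero $x\in\F_P^{k+1}$, let $\Lambda_x$ be the unimodular lattice generated by $w_0,\dots,w_k$ and $P^{-1}\sum_ix_iw_i$. If $x_0\neq0$, then $\Lambda_x=\Lambda(w,\alpha)$ with $\alpha_i=x_i\bar x_0/P$. Regard the factors of $\Phi$ as functions of $x$, equal to zero when $x_0=0$. They satisfy the hypothesis of Lemma \ref{lem:chambers} with step $1$ and error $O(e^{-r})$.

For $0\leq i<j$, the substitution $x_i\mapsto x_i+x_j$ replaces $\Lambda_x$ with $g'\Lambda_x$, where $g'$ sends $w_j$ to $w_j+w_i$ and fixes the other $w_l$. We have $g'=1+O(Q_i/Q_j)=1+O(e^{-r})$. Suppose that $\Lambda_x=g\Lambda$, with $g$ near the identity, and put $v_l:=g^{-1}w_l\in\Lambda$. Then $(g'g)^{-1}w$ is obtained from $v$ by replacing $v_j$ with $v_j-v_i$, which is one of the moves \eqref{eq:moves}. Hence $x\mapsto\tilde\phi_j(\Lambda_x,w)$, extended by zero at $x=0$, is $(i,j)$-stable with error $O(e^{-r/2})$. Lemma \ref{lem:chambers}, averaged over $P$, gives the required bound.

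\subsection{The General Case}

We reduce to the previous case by lowering the $Q_j$ to $\tilde Q_j:=Q_0e^{A_j}$. Let $\delta:=\int\Psi\circ y_{\tilde Q}$. Denote by $\Sigma^*(\phi)$ the sum in the proposition, divided by $V^d$. Let $\Sigma(\phi)$ be the same normalised sum, taken over all $v\in\mc C$ for which $v_J:=(v_j)_{j\in J}$ is primitive. For such $v$ we still have $y(u)\in\mc X_J$. Define $\tilde\Sigma^*$ and $\tilde\Sigma$ in the same way, with $\tilde Q$ in place of $Q$.

Let $\ind(v)$ be the index of $\Z v_1+\dots+\Z v_k$ in its saturation. The lattice $\Z^k$ has $O(q^{k-1+o(1)})$ sublattices of index $q$. By \eqref{eq:unfold}, the mean over all lattices of the number of tuples of index $q$ in a slightly enlarged cell is thus $O(q^{-2+o(1)}V^d)$. Averaging over a ball of radius $e^{-O(cr)}$ about $\Lambda$, we obtain, for every $q_0\geq1$,
\begin{equation}\label{eq:mobius}
\sum_{v\in\mc C}\Big|1_{\ind(v)=1}-\sum_{q\leq q_0,\ q\mid\ind(v)}\mu(q)\Big|\leq\sum_{\substack{v\in\mc C\\ \ind(v)>q_0}}\ndiv(\ind(v))\ll e^{O(cr)}q_0^{-1/2}V^d.
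\end{equation}
The same holds for $\tilde Q$. For square-free $q$, the condition $q\mid\ind(v)$ depends only on $v$ modulo $q\Lambda$. Below, $q_0$ will be a small power of $e^r$, and the constant $c$ in the assumption on $\Lambda$ is chosen last.

For $j\in I$, divide the range of $u_j$ into equal cubes of side $\zeta_j\asymp e^r/\tilde Q_j\leq e^{-A_j}$. The points of $\Lambda/Q_j$, and those of $\Lambda/\tilde Q_j$, are equidistributed among these cubes with relative error $O(e^{-r/2})$. The same is true within each residue class modulo $q\leq e^{r/4}$. By $c)$, the value of $\Psi(y(u))$ changes by $O(e^{-r})$ when $u_j$ varies within a cube.

Choose one point of $\Lambda/Q_j$ in each cube, uniformly and independently. Define $\phi'$ on the cell for $\tilde Q$ by replacing each $u_j$, $j\in I$, with the chosen point of its cube, and then evaluating $\phi$. Since $\zeta_j\ll e^{-A_j}$, this replacement turns a move \eqref{eq:moves} into a move of the same form. Hence $\phi'$ is admissible, and the previous case gives $\tilde\Sigma^*(\phi')\ll e^{-c_1r}$ for some $c_1>0$.

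For fixed primitive $v_J$, the summand in $\tilde\Sigma(\phi')$ is constant, up to $O(e^{-r})$, on each product of cubes. For square-free $q$, the proportion of residues of $(v_j)_{j\in I}$ with $q\mid\ind(v)$ is multiplicative, independent of $v_J$, and $O(q^{-2+o(1)})$. Thus \eqref{eq:mobius} gives
$$\tilde\Sigma^*(\phi')=\tilde\Sigma(\phi')\prod_{\ell\text{ prime}}\ \prod_{i=2}^{|I|+1}(1-\ell^{-i})+O(e^{-c_2r})$$
for some $0<c_2\leq\min\{c_1,1/2\}$. The mean of $\tilde\Sigma(\phi')$ over the chosen points is $\Sigma(\phi)+O(e^{-r/2})$. We deduce that $\Sigma(\phi)\ll e^{-c_2r}$ for every admissible $\phi$.

Finally, apply \eqref{eq:mobius} to $\Sigma^*(\phi)$ and split each $v_i$ into residue classes modulo $q$. Since $k\geq2$, the indicator function of a class of $v_i$ can be absorbed into some $\phi_j$ with $j\neq i$, and this preserves admissibility. Hence
$$\Sigma^*(\phi)\ll q_0^{dk+1}e^{-c_2r}+e^{O(cr)}q_0^{-1/2}.$$
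Taking $q_0$ to be a sufficiently small power of $e^r$ completes the proof.

\section{Correlations Modulo a Prime}\label{sec:finite}

It remains to prove Lemma \ref{lem:chambers}. We argue by induction on $k$. Put $H:=\lfloor(\eta+1/P)^{-\varepsilon}\rfloor$, where $\varepsilon>0$ is small in terms of $k$. We may assume that $H$ is large and that $D\leq H$, since the lemma is trivial otherwise.

\subsection{The Case $k=1$}

We use the following form of the theorem of Bourgain and Gamburd.

\begin{theorem}[Bourgain--Gamburd]\label{thm:BG}
For every $\gamma'>0$ there is $c>0$ such that the following holds for all large primes $P$. Let $\mu$ be a symmetric probability measure on $\SL_2(\F_P)$ that gives mass at most $P^{-\gamma'}$ to every coset of every proper subgroup. Then $\mu$ has norm at most $P^{-c}$ in every unitary representation without non-zero invariant vectors.
\end{theorem}

Indeed, a bounded number of applications of the flattening estimate \cite[Proposition 2]{BG08} gives $\|\mu^{*l}\|_2\leq P^{-5/4}$ for some $l=O_{\gamma'}(1)$. Non-trivial irreducible representations have dimension at least $(P-1)/2$, so $\mu^{*l}$ has norm $O(P^{-1/4})$ in each of them.

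The matrices $a=\left(\begin{smallmatrix}1&0\\2D&1\end{smallmatrix}\right)$ and $b=\left(\begin{smallmatrix}1&2D\\0&1\end{smallmatrix}\right)$ freely generate a subgroup $\mc G$ of $\SL_2(\Z)$. Let $\mc A$ and $\mc B$ be the averages of $a^i$ and of $b^i$ over $|i|\leq H$. Let $\mc W$ be the set of reduced words that begin with $a^{\pm1}$. The sets $b^i\mc W$ are pairwise disjoint, and so are the sets $a^i(\mc G\setminus\mc W)$. Hence, on $\ell^2(\mc G)$,
$$\|\mc A\mc B\|\leq\|\mc A1_{\mc G\setminus\mc W}\|+\|1_{\mc W}\mc B\|\leq2(2H+1)^{-1/2}.$$
Let $l:=\lfloor\log P/(400\log H)\rfloor$, which is at least $3$ for small $\varepsilon$. The symmetric probability measure $\mu:=(\mc A\mc B^2\mc A)^l$ gives mass at most $(2/H)^l$ to each element of $\mc G$. It is supported on matrices of operator norm at most $H^{12l}$.

By Dickson's classification, the image in $\mathrm{PSL}_2(\F_P)$ of a proper subgroup of $\SL_2(\F_P)$ is metabelian or has order at most $60$. Let $g_1,g_2,\dots$ be the elements of the support of $\mu$ that reduce into a given left coset of such a subgroup. Their reductions are distinct, so in the second case there are at most $120$ of them. In the first case, any two elements $x,y$ of the form $g_1^{-1}g_i$ satisfy $[[x,y],[x^{-1},y]]\equiv\pm1\pmod P$. This matrix has norm at most $H^{384l}<P/2$, and $-1\notin\mc G$, so it equals $1$. In a free group, this forces $x$ and $y$ to commute. The elements $g_1^{-1}g_i$ thus lie in a cyclic group, and they have word length at most $8lH$. There are therefore $O(lH)$ of them.

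The coset has mass $O(lH(2/H)^l)\leq P^{-c}$, and Theorem \ref{thm:BG} applies. It shows that $\|\mc A\mc B\|\leq H^{-c}$ on functions of mean zero on $\F_P^2\setminus\{0\}$. Replacing $\Phi$ with $\mc A\Phi$ and $\phi_1$ with $\mc B\phi_1$ costs $O(H\eta)$. Hence
$$\E\big((\Phi-\E\Phi)\phi_1\big)\ll H^{-c}+H\eta+P^{-2},$$
as required.

\subsection{The Inductive Step}

Let $k\geq2$ and $\delta:=\E\Phi$. We call a quantity \emph{small} if it is $O(H^C(\eta+1/P)^c)$, with $C$ and $c$ independent of $\varepsilon$. Replace $x_0$ by $x_0+aDx_1$ and average over $1\leq a\leq H$. This changes $\phi_1$ by a small amount, so the Cauchy--Schwarz inequality removes that factor. The square of the correlation is then bounded by $O(1/H)$, plus a small error, plus an average of expressions
\begin{equation}\label{eq:doubled}
\E\Big((\Phi'-\delta)(\Phi''-\delta)\prod_{j\geq2}\phi_j'\phi_j''\Big).
\end{equation}
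Here $f'(x):=f(x)$ and $f''(x):=f(x_0+D_1x_1,x_1,\dots,x_k)$, for some integer $D_1$ with $0<|D_1|\leq DH<P$. It suffices to show that \eqref{eq:doubled} is small.

Introduce the coordinates $u:=x_0$ and $v:=x_1+u/D_1$, so that
$$f'=f(u,v-u/D_1,x_2,\dots,x_k),\qquad f''=f(D_1v,v-u/D_1,x_2,\dots,x_k).$$
Fix $u$ and consider the variables $(v,x_2,\dots,x_k)$, with $v$ in the role of $x_0$. For the step $D|D_1|$ and a small error, the factors in \eqref{eq:doubled} behave as follows.
\begin{itemize}
\item[$i)$] Each $\Phi''_\pi$ is stable under $x_i\mapsto x_i+DD_1v$ for $i\geq2$. It therefore satisfies the hypothesis on $\Phi_\pi$ for the ordering induced on $\{2,\dots,k\}$.
\item[$ii)$] The same holds for $\Phi'_\pi$ if $\pi$ begins with $0,1$. Indeed, $D_1v=x_0+D_1x_1$, and both $0$ and $1$ precede $i$.
\item[$iii)$] If $\pi$ begins with $0,j$, where $j\geq2$, then $\Phi'_\pi$ is stable under adding $D|D_1|x_j$ to $v$, or to any $x_i$ with $i\geq2$ and $i\neq j$. It therefore satisfies the hypothesis on $\phi_j$.
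\item[$iv)$] Both $\phi'_j$ and $\phi''_j$ satisfy the hypothesis on $\phi_j$, since $\phi_j$ is $(i,j)$-stable for all $i<j$, including $i=0$ and $i=1$.
\end{itemize}
Let $\Phi_+$ be the product of the $\Phi_\pi$ over the orderings that begin with $0,1$. Expand \eqref{eq:doubled} and apply the inductive hypothesis to each term. The product of the factors of types $iii)$ and $iv)$ may be replaced by its mean for the given $u$. Up to a small error, \eqref{eq:doubled} thus equals
$$\E\big(\Theta\cdot(\Phi''-\delta)\big),\qquad\Theta:=\Phi_+'\,b_1(u)-\delta\,b_2(u),$$
for some functions $b_1,b_2$ bounded by $1$.

Now fix $x_2,\dots,x_k$ instead. The function $\Theta$ changes by $O(\eta)$ under $v\mapsto v+Du$. The function $\Phi''$ changes by $O(\eta)$ under $u\mapsto u+DD_1^2v$, since this subtracts $D$ times its first argument from its second. By the case $k=1$, with step $DD_1^2$, we may replace $\Phi''$ by its mean over $(u,v)$, which is
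$$\bar\Phi(x_2,\dots,x_k):=\E_{x_0,x_1}\Phi.$$

Finally, let $j\geq2$ and $f_j:=\bar\Phi-\E_{x_j}\bar\Phi$. This function does not depend on $x_0$ and has mean zero in $x_j$, while $\Phi$ is $(j,0)$-stable. The case $k=1$, in the variables $(x_0,x_j)$, shows that $\E f_j^2=\E(\Phi f_j)$ is small. Averaging over $x_2,\dots,x_k$ one at a time, we conclude that $\bar\Phi-\delta$ has small $L^2$ norm. Hence \eqref{eq:doubled} is small, and a sufficiently small choice of $\varepsilon$ completes the proof of Lemma \ref{lem:chambers}.

\end{document}
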